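\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\Co}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\En}{\mathcal E}
\newcommand{\df}{\mathfrak d}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Rem}[Th]{Remark}
\begin{document}

\title[Corona Theorem on Multi-Ended Coverings]{The Corona Theorem for $H^\infty$ on Multi-Ended Coverings of Compact Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Corona theorem, bounded holomorphic function, regular covering, space of ends}
\subjclass[2020]{Primary 30H80. Secondary 30F20, 46J15.}

\begin{abstract}
The corona theorem holds, with polynomial bounds, on every regular covering of a compact Riemann surface that has more than one end and whose points are separated by bounded holomorphic functions.
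\end{abstract}
\maketitle

\section{Formulation of Main Results}

Let $R$ be a connected regular unbranched covering of a compact Riemann surface, with deck group $G$, and let $H^\infty(R)$ be its algebra of bounded holomorphic functions. The \emph{corona problem} asks whether $R$ is dense in the maximal ideal space of $H^\infty(R)$. Equivalently, it asks whether every $f=(f_1,\dots,f_n)\in H^\infty(R)^n$ with
\begin{equation}\label{data}
0<\delta\le |f|\le 1\quad\text{on }R
\end{equation}
admits $g_1,\dots,g_n\in H^\infty(R)$ such that $\sum f_jg_j=1$. Here $|\cdot|$ is the Euclidean norm.

The answer is positive for the disk \cite{C1}, for finite bordered surfaces \cite{A,S}, for Denjoy domains \cite{C2,GJ} and for the surfaces of Jones and Marshall \cite{JM}. It is negative for general Riemann surfaces, by examples of Cole (see \cite{Gam}) and of Barrett and Diller \cite{BD}. For coverings of a base with boundary, Brudnyi proved the following \cite{Br1,Br3}; see also \cite{Br2}.

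\begin{ThA}
If $S'$ is an unbranched covering of a finite bordered Riemann surface, then the corona theorem holds for $H^\infty(S')$, and this algebra has Bass stable rank one.
\end{ThA}

A compact base supplies no bounded functions of its own, and here L\'arusson \cite{L} found a counterexample.

\begin{ThB}
There is a regular covering of a compact Riemann surface on which bounded holomorphic functions separate points and the corona theorem fails.
\end{ThB}

His surface is the preimage of a curve in a compact quotient of a bounded domain of dimension at least two. The main result of this paper shows that every such counterexample has exactly one end.

\begin{Th}\label{main}
Suppose that $R$ has more than one end and that $H^\infty(R)$ separates its points. Then for every $f$ satisfying \eqref{data} there are $g_1,\dots,g_n\in H^\infty(R)$ with
\[
\sum_{j=1}^n f_jg_j=1,\qquad \|g_j\|_\infty\le C\delta^{-\kappa}.
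\]
The exponent $\kappa$ depends only on $R$, and $C$ only on $R$ and $n$.
\end{Th}

The ends of $R$ are those of the group $G$. Nothing is assumed about the genus of $R$, its Green function, or the one-ended pieces from which it is assembled.

The separation hypothesis can be tested on a single curve. A \emph{cut} is a finite union $\gamma\subset R$ of disjoint real-analytic loops such that $R\setminus\gamma$ consists of two unbounded domains $T^+,T^-$, each with boundary $\gamma$. We orient $\gamma$ as the boundary of one of them. A cut exists exactly when $R$ has more than one end. Consider the condition
\begin{itemize}
\item[(C)] if $\omega$ is a holomorphic $1$-form on a connected neighbourhood of $\gamma$ and $\int_\gamma p\,\omega=0$ for all $p\in H^\infty(R)$, then $\omega=0$.
\end{itemize}

\begin{Th}\label{crit}
The hypotheses of Theorem \ref{main} hold if and only if some cut satisfies {\rm(C)}. In that case the points of $R$ are already separated by the holomorphic functions that extend continuously to the end compactification of $R$.
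\end{Th}

\begin{Ex}
Let $\Gamma_1$ be a torsion-free cocompact Fuchsian group acting on the unit disk. Let $\Delta$ be a small round disk inside it, and let $\Gamma_2$ be a Schottky group of rank $k\ge2$ whose defining disks lie in $\Delta$. By Klein's combination theorem \cite{M}, $\Gamma_1*\Gamma_2$ acts on a plane domain $\Omega\supset\partial\Delta$ with compact quotient. The quotient is a connected sum $\Sigma_1\#\Sigma_2$ along $\partial\Delta$, where $\pi_1(\Sigma_1)=\Gamma_1$ and $\Sigma_2$ has genus $k$. For suitable standard generators $a_i,b_i$ of $\pi_1(\Sigma_2)$, the map $\pi_1(\Sigma_2)\to\Gamma_2$ sends the $a_i$ to free generators $x_i$ and kills the $b_i$.

Let $Q$ be any infinite group with generators $q_1,\dots,q_k$. Put $a_i\mapsto(x_i,1)$ and $b_i\mapsto(1,q_i)$. This defines a covering $R$ of $\Sigma_1\#\Sigma_2$ with deck group $\Gamma_1*(\Gamma_2\times Q)$. It covers $\Omega$, and $\partial\Delta$ lifts homeomorphically to a cut in $R$. Since $\Omega$ omits a disk on each side of $\partial\Delta$, the algebra $H^\infty(\Omega)$ is dense in $C(\partial\Delta)$. So (C) holds and Theorem \ref{main} applies. The $(\Gamma_2\times Q)$-covering of $\Sigma_2$ has one end and is not simply connected, so it is not planar. Hence $R$ has infinite genus.
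\end{Ex}

\begin{Rem}
(1) On a plane domain, $H^\infty$ either separates points or consists of constants. Thus Theorem \ref{main} and Carleson's theorem give the corona theorem on all planar regular coverings of compact surfaces, Schottky domains included.

(2) The paper extends the first assertion of Theorem A to a compact base. It does not determine the stable rank of $H^\infty(R)$.
\end{Rem}

Section 2 contains auxiliary results. Section 3 proves an F.~and M.~Riesz theorem on the space of ends and derives from it a substitute for the Cauchy kernel. Section 4 approximates $f$ by a map whose gradient is a Carleson measure in a dual sense, and Section 5 proves Theorem \ref{main}. The overall scheme (approximation by stopping times, duality, the Koszul complex) is that of Carleson, H\"ormander, Varopoulos and Wolff; see \cite[Ch.~VIII]{Gar}. Martingales adapted to a complex measure are familiar from $Tb$ theorems such as \cite{NTV}. Lemma \ref{wermer} follows Wermer's method \cite{W}.

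\section{Auxiliary Results}

\noindent{\bf 2.1.} From now on $H^\infty(R)\ne\Co$; this follows from either condition in Theorem \ref{crit}. We fix a cut $\gamma$. The letters $c,C$ denote positive constants depending on $R$ and the choices made below, and from Section 4 on also on $n$.

Give $R$ its Poincar\'e metric $\varrho|d\zeta|$ of curvature $-1$, with distance $d$, balls $B(z,r)$ and area $dA$. Put $|a\,d\zeta|=|a|/\varrho$. Then $|df|\le1$ for every holomorphic $f$ with $|f|\le1$. Write $M_{z,r}u$ for the mean of the lift of $u$ over the ball of radius $r$ about a lift of $z$ in the universal covering. A holomorphic $1$-form $\omega$, possibly vector-valued, satisfies $\Delta\log|\omega|\ge-1$. Hence
\begin{equation}\label{sub}
\log|\omega(z)|\le M_{z,r}\log|\omega|+C(r).
\end{equation}

Let $\En$ be the space of ends of $R$. A \emph{branch} is a $G$-translate of $T^+$ or $T^-$. When a measure on $\En$ is evaluated on a branch, we mean its set of ends. Let $\mathcal L$ be the space of smooth functions on $R$ whose differential has compact support. These functions induce exactly the locally constant functions on $\En$.

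\medskip\noindent{\bf 2.2.} Fix $o\in R$ and $z_*\in\gamma$, and put $D_0=\operatorname{diam}\gamma$. Choose a maximal set $E\subset G$ such that $o$ and the points $z_x=xz_*$, $x\in E$, have mutual distances at least $2D_0+3$. Fix $D\ge D_0+2$ such that the balls $B(z_x,D-1)$ cover $R$. A ball of radius $r$ contains at most $Ce^r$ of the points $z_x$.

Let $\gamma_x=x\gamma$ and let $T_x$ be the side of $\gamma_x$ not containing $o$. Orient $\gamma_x$ as the boundary of the other side. Put
\[
B_x=B(z_x,D),\quad W_x=T_x\cup B(z_x,D+1),\quad |x|=d(o,z_x),\quad d(x,y)=d(z_x,z_y),
\]
and $R_j=\{z: j\le d(o,z)<j+1\}$.

\begin{Lm}\label{tree}
{\rm(a)} Any two branches $T_x,T_y$ are nested or disjoint, and $T_y\subset T_x$ if $z_y\in T_x$.

{\rm(b)} If $z\in W_x$, then $\bigl||x|+d(z_x,z)-d(o,z)\bigr|\le 2D+2$. For given $z$ and $j$, at most $C$ indices $x$ satisfy $z\in W_x$ and $j\le|x|<j+1$.

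{\rm(c)} Every unbounded open set with compact boundary contains branches $T_x$ with $|x|$ arbitrarily large.
\end{Lm}

\begin{proof}
For $x\ne y$, the curve $\gamma_y$ lies in a ball missing $\gamma_x$, hence on one side of $\gamma_x$. If $\gamma_y\subset T_x$, then the connected set $R\setminus T_x$ contains $o$ and misses $\gamma_y$, so $T_y\subset T_x$. If neither curve lies in the other branch, then $T_x$ misses $\gamma_y$ and its closure is not contained in $\overline T_y$, so $T_x\cap T_y=\emptyset$. This proves (a).

A shortest geodesic from $o$ to a point of $T_x$ meets $\gamma_x$. So for $z\in W_x$ the point $z_x$ lies within $D+1$ of a fixed shortest geodesic from $o$ to $z$, which gives (b). In (c), choose $\gamma_x$ in the given set with $|x|$ large. Then $\overline T_x$ misses the boundary of that set.
\end{proof}

\noindent{\bf 2.3.} The next two lemmas use the cocompactness of $G$.

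\begin{Lm}\label{peak}
Let $T$ be a branch.

{\rm(a)} There is $p\in H^\infty(R)$ with $\sup_T|p|>\max_{\partial T}|p|$.

{\rm(b)} For every nonconstant $q\in H^\infty(R)$ and every $r$ there are two balls of radius $r$ in $T$ that $q$ maps into two disjoint closed disks.
\end{Lm}

\begin{proof}
Let $F:R\to\Co^m$ be bounded and holomorphic. Let $K$ be its set of limits along sequences tending to infinity in $T$. Suppose that $w\in K$ is a farthest point of $K$ from some point $w'$, and that $F(z_k)\to w$ along such a sequence. Write $z_k=g_k\zeta_k$ with $g_k\in G$ and $\zeta_k$ bounded. Every limit $F_\infty$ of $F\circ g_k$ takes values in $K$ and attains $w$. It is constant, by the maximum principle for $|F_\infty-w'|$. Hence
\begin{equation}\label{flat}
\sup_{B(z_k,r)}|F-w|\to0\quad\text{for every }r.
\end{equation}

If (a) fails, the unit ball of $H^\infty(R)$ is precompact in the supremum norm on $T$, by Montel's theorem. Take $q$ in this ball and points $\zeta,\zeta'$ with $|q(\zeta)-q(\zeta')|>3\varepsilon>0$. Let the components of $F$ form an $\varepsilon$-net on $T$ for the functions $q\circ g$, $g\in G$. By \eqref{flat}, there are arbitrarily large balls in $T$ on which all these functions oscillate by at most $3\varepsilon$. Such a ball contains $g^{-1}\zeta$ and $g^{-1}\zeta'$ for some $g$, a contradiction.

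For (b) take $F=q$. If $K=\{w\}$, apply the maximum principle on $T$ to $p^m(q-w)$, with $p$ from (a), and let $m\to\infty$. This gives $q=w$ on an open set, which is false. So $K$ has positive diameter. Apply \eqref{flat} to two points of $K$ realizing it.
\end{proof}

We use the theorem of Wermer and Stolzenberg \cite{St}: \emph{if $Y\subset\Co^m$ is a finite union of compact $C^1$ curves and $\widehat Y$ is its polynomial hull, then $\widehat Y\setminus Y$ is a possibly empty analytic subset of $\Co^m\setminus Y$.}

\begin{Lm}\label{wermer}
If $H^\infty(R)$ separates points, then $\gamma$ satisfies {\rm(C)}.
\end{Lm}

\begin{proof}
Suppose that $\omega\ne0$ annihilates $H^\infty(R)$ on $\gamma$. Take a nonconstant $q\in H^\infty(R)$ and a generic boundary point of the unbounded component of $\Co\setminus q(\gamma)$. A small disk $\Delta$ about this point is divided by the arc $q(\gamma)\cap\Delta$ into two parts, one of which lies in the unbounded component. Call the other part $\Delta^+$. The pieces of $\gamma$ over the arc are given by distinct holomorphic inverse branches $\zeta_1,\dots,\zeta_s:\Delta\to R$ of $q$.

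For $p\in H^\infty(R)$, the integral $\int_\gamma p\,\omega/(q-t)$ vanishes for large $t$, hence on the unbounded component. By the jump formula,
\[
\frac1{2\pi i}\int_\gamma\frac{p\,\omega}{q-t}=\sum_{i=1}^s\pm\Bigl(p\,\frac{\omega}{dq}\Bigr)(\zeta_i(t)),\qquad t\in\Delta^+ .
\]
Fix $t$ with $\omega(\zeta_1(t))\ne0$. Multiplying $p$ by a fixed function that equals $1$ at $\zeta_1(t)$ and $0$ at the other $\zeta_i(t)$, we get $|p(\zeta_1(t))|\le C_t\max_\gamma|p|$. Taking powers replaces $C_t$ by $1$. Thus $|p|\le\max_\gamma|p|$ for all $p$ on a nonempty open subset of one side $T$ of $\gamma$.

The curve $\{(z,w):q(z)=q(w)\}$ has countably many irreducible components. By Baire's theorem there is $q_1\in H^\infty(R)$ such that $q_1(z)-q_1(w)$ vanishes identically only on the diagonal component. Let $F=(q,q_1,p)$, with $p$ from Lemma \ref{peak}(a), and $Y=F(\gamma)$. The set $Z=T\cap F^{-1}(Y)$ is countable and closed in $T$, so $T\setminus Z$ is connected. The preimage of $\widehat Y\setminus Y$ is analytic in $T\setminus Z$ and has interior points. Hence $F(T)\subset\widehat Y$, contrary to the choice of $p$.
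\end{proof}

\section{Proof of Theorem \ref{crit}}

Lemma \ref{wermer} proves one implication. \emph{For the rest of the paper we assume that $\gamma$ satisfies} (C). Then so do all its translates.

\medskip\noindent{\bf 3.1.} We begin with a theorem of F.~and M.~Riesz type.

\begin{Th}\label{riesz}
Let $\omega$ be a holomorphic $1$-form on $T=T_{x_0}$ with $\sup_j\int_{R_j\cap T}|\omega|\,dA<\infty$. If $\int d\chi\wedge\omega=0$ for all $\chi\in\mathcal L$ supported in $T$, then $\omega=0$.
\end{Th}

\begin{proof}
Assume $\omega\ne0$.

\emph{Step 1: boundary measures.} For $p\in H^\infty(R)$ and $\chi\in\mathcal L$ supported in $T$, put $\nu_p(\chi)=\int d\chi\wedge p\,\omega$. By Stokes' theorem this depends only on $\chi|_\En$. Replace $\chi$ by $\chi\cdot\min\{1,(d(o,\cdot)-j)_+\}$. For large $j$ we get
\begin{equation}\label{shell}
|\nu_p(\chi)|\le C\|p\|_\infty\int_{R_j\cap T}|\chi|\,|\omega|\,dA.
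\end{equation}
So $\nu_p$ is a measure on the ends of $T$. We have $\nu_1=0$, and $\nu_p(T_x)=\int_{\gamma_x}p\,\omega$ for $T_x\subsetneq T$.

By \eqref{shell}, the measures $|\nu_p|$ with $\|p\|_\infty\le1$ are dominated by a multiple of a weak limit of the measures $|\omega|\,dA|_{R_j\cap T}$. Let $\mu$ be their least upper bound and write $\nu_p=h_p\mu$. Condition (C) gives $\mu\neq0$. Hence \eqref{shell} gives $\int_{R_j\cap T}|\omega|\,dA\ge c$ for all large $j$. In this proof the constants may depend on $\omega$.

\emph{Step 2: dominant branches.} Put $a_x=\int_{B_x\cap T}|\omega|\,dA$. The sums of $a_x$ over $j\le|x|<j+1$ are bounded. Call $y$ \emph{dominant} if $a_y>0$ and $a_x\le e^{3d(x,y)}a_y$ for all $x$. We claim that
\begin{equation}\label{dom}
\mu(T_y)\ge c\,a_y\quad\text{for all but finitely many dominant }y.
\end{equation}
Indeed, along any sequence of dominant $y$ with $|y|\to\infty$, a subsequence of the forms $y^*\omega/a_y$ converges to a nonzero holomorphic form on $R$. By (C), the limit does not annihilate some $p$ on $\gamma$. Testing $\omega$ on $\gamma_y$ with $p\circ y^{-1}$ bounds $\mu(T_y)/a_y$ from below along the subsequence. This proves \eqref{dom}.

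If $a_x>0$, an index $y$ maximizing $e^{-3d(x,y)}a_y$ is dominant, and $a_x\le e^{-3d(x,y)}a_y$. Therefore, for large $j$,
\[
c\le\sum_{||x|-j|\le D+1}a_x\le C\sum_{y\text{ dominant}}e^{-||y|-j|}a_y .
\]
So for some fixed $r$, the sum of $a_y$ over dominant $y$ with $||y|-j|\le r$ is bounded below. The corresponding branches have bounded overlap by Lemma \ref{tree}(b). By \eqref{dom}, their union has $\mu$-measure bounded below, uniformly for large $j$. Thus the set of ends lying in infinitely many dominant branches has positive $\mu$-measure.

\emph{Step 3: passage to a limit.} By the minimality of $\mu$, some $h_p$ is nonzero on a subset of positive measure of this set. The branches $T_x$ are nested or disjoint, so Lebesgue's differentiation theorem holds for them. Choose an end $\xi$ in the subset that is a Lebesgue point of all $h_{p^m}$, $m\ge0$. For polynomials $P(t)$ define a linear functional by $\ell(t^m)=h_{p^m}(\xi)$. Then $\ell(1)=0$ and $\ell(t)\ne0$.

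Let $T_{y_k}$ be dominant branches shrinking to $\xi$, and put $m_k=\mu(T_{y_k})$. Uniformly for $T_x\subset T_{y_k}$,
\begin{equation}\label{leb}
\int_{\gamma_x}P(p)\,\omega=\ell(P)\,\mu(T_x)+o(m_k).
\end{equation}
By \eqref{dom} we may pass to a subsequence such that $y_k^*\omega/m_k\to\omega_\infty$ and $p\circ y_k\to q$ locally uniformly on $R$, and $y_k^{-1}T_{y_k}=T^+$, say. Taking $x=y_k$ in \eqref{leb} gives $\int_\gamma P(q)\,\omega_\infty=\ell(P)$. Hence $\omega_\infty\ne0$ and $q$ is nonconstant.

By Lemma \ref{peak}(b) there are balls $B',B''\subset T^+$ of radius $2D$ that $q$ maps into disjoint closed disks $\Delta',\Delta''$. The ball $y_kB'$ contains some $\gamma_{x_k}$, and $T_{x_k}\subset T_{y_k}$. Passing to a subsequence, we may assume that the oriented curve $\gamma'=y_k^{-1}\gamma_{x_k}$ is independent of $k$, and that $\mu(T_{x_k})/m_k\to m'$. For every $p'\in H^\infty(R)$ we have $|\int_{\gamma'}p'\omega_\infty|\le m'\|p'\|_\infty$, so $m'>0$ by (C). By \eqref{leb},
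\[
m'\ell(P)=\int_{\gamma'}P(q)\,\omega_\infty .
\]
Thus $|\ell(P)|\le C\max_{\Delta'}|P|$, and in the same way $|\ell(P)|\le C\max_{\Delta''}|P|$. By Runge's theorem there are polynomials converging to $t$ on $\Delta'$ and to $0$ on $\Delta''$. Hence $\ell(t)=0$, a contradiction.
\end{proof}

\noindent{\bf 3.2.} For a $(0,1)$-form $\sigma$ and $\beta\ge0$ put
\[
\|\sigma\|_\beta=\sum_{j\ge0}e^{\beta j}\operatorname*{ess\,sup}_{R_j}|\sigma| .
\]
Changing the base point $o$ gives an equivalent norm.

\begin{Lm}\label{dense}
Let $W\subset R$ be an unbounded domain with compact, possibly empty, boundary. Let $\sigma$ be a smooth $(0,1)$-form with compact support in $W$. Let $\zeta_1,\dots,\zeta_m\in W$ be distinct, $w_1,\dots,w_m\in\Co$ and $\varepsilon>0$. Then there is $u\in\mathcal L$ supported in $W$ with $\|\db u-\sigma\|_0<\varepsilon$ and $|u(\zeta_i)-w_i|<\varepsilon$ for all $i$.
\end{Lm}

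\begin{proof}
Otherwise the Hahn--Banach theorem gives a nonzero pair $(\omega,b)$ such that
\[
\int\db u\wedge\omega+\sum b_iu(\zeta_i)=0
\]
for all $u\in\mathcal L$ supported in $W$. Here $b\in\Co^m$, and $\omega$ is a $(1,0)$-form on $W$ with measure coefficients whose masses on the sets $R_j\cap W$ are bounded. By Weyl's lemma, $\omega$ is holomorphic off the $\zeta_i$. By Lemma \ref{tree}(c) and Theorem \ref{riesz}, it vanishes off the $\zeta_i$. So $\omega$ is a sum of point masses, and the relation forces $\omega=0$ and $b=0$.
\end{proof}

Given $\alpha>0$, let $\mathcal H$ be the algebra of continuous functions on $R$ with finite norm
\[
\|u\|_{\mathcal H}=\sup_R|u|+\sup_{j\ge0}\ \sup_V\ e^{\alpha j}\operatorname{osc}_Vu,
\]
where $V$ runs over the components of $R\setminus\overline{B(o,j)}$. This norm is submultiplicative, and changing $o$ gives an equivalent norm. Elements of $\mathcal H$ extend continuously to $R\cup\En$, and $\mathcal L\subset\mathcal H$.

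\begin{Prop}\label{solve}
There is $\alpha>0$ such that for every bounded $(0,1)$-form $\sigma$ with compact support, the equation $\db u=\sigma$ has a solution satisfying
\[
\sup_R|u|\le C\|\sigma\|_0,\qquad \|u\|_{\mathcal H}\le C\|\sigma\|_\alpha .
\]
\end{Prop}

\begin{proof}
Put $W^\pm=T^\pm\cup B(z_*,D+1)$ and fix $\varepsilon>0$. We first find $r\ge1$, $C_0$ and numbers $\varepsilon_j\ge0$, with $\varepsilon_j=0$ for $j>r$ and $\sum\varepsilon_j\le\varepsilon$, having the following property. If $|\sigma|\le1$ and $\sigma$ vanishes outside $B(z_*,D)$, then for either sign there is a continuous $u$ such that
\begin{itemize}
\item $u$ is supported in $W^\pm$, $|u|\le C_0$, and $u$ is locally constant outside $B(z_*,r)$;
\item $|\db u-\sigma|\le\varepsilon_j$ where $j\le d(z_*,\cdot)<j+1$.
\end{itemize}

A Behnke--Stein Cauchy kernel gives a continuous $v$ on $B(z_*,D+1)$ with $\db v=\sigma$ and $|v|\le C$. Fix a cutoff $\chi$ supported in this ball and equal to $1$ on $B(z_*,D+\frac12)$. Then $\db(\chi v)=\sigma+v\,\db\chi$. By Montel's theorem, the forms $v\,\db\chi$ lie in a precompact set for the supremum norm. Choose a finite $\varepsilon/(2D+4)$-net $\tau_1,\dots,\tau_m$ among them. Lemma \ref{dense} gives $u_i^\pm\in\mathcal L$ supported in $W^\pm$ with $\|\db u_i^\pm-\tau_i\|_0<\varepsilon/(4m)$, the norm being based at $z_*$. The functions $u=\chi v-u_i^\pm$ have the required property.

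Now let $\sigma$ be as in the statement. Split it as $\sum\sigma_x$ by a measurable partition subordinate to the balls $B_x$. Put $t_i=\max\{\sup|\sigma_x|: i\le|x|<i+1\}$, with $t_i=0$ if there is no such $x$. Then $\sum e^{\beta i}t_i\le C\|\sigma\|_\beta$ for $0\le\beta\le1$. Translating and rescaling the construction above gives functions $u_x$ supported in $W_x$. Put $u'=\sum u_x$ and $\sigma'=\sigma-\db u'$. By Lemma \ref{tree}(b),
\[
|\sigma'|\le C\sum_j\varepsilon_j\sum_{|i-k+j|\le C}t_i\quad\text{on }R_k .
\]
Thus $\|\sigma'\|_\beta\le C\varepsilon e^{\beta r}\|\sigma\|_\beta$, with $C$ independent of $\varepsilon$. Fix $\varepsilon$ with $C\varepsilon\le1/4$, and then put $\alpha=(\log2)/r$. We obtain $\|\sigma'\|_\beta\le\frac12\|\sigma\|_\beta$ for $\beta=0$ and $\beta=\alpha$.

Lemma \ref{tree}(b) also gives $|u'|\le C\sum t_i\le C\|\sigma\|_0$. On a component of $R\setminus\overline{B(o,j)}$, the $u_x$ with $|x|\le j-r$ are constant. The sum of the others is at most $Ce^{-\alpha j}\|\sigma\|_\alpha$. Hence $\|u'\|_{\mathcal H}\le C\|\sigma\|_\alpha$. The form $\sigma'$ again has compact support. Iterate and sum the resulting series.
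\end{proof}

We fix this $\alpha$.

\begin{Cor}\label{interp}
For $W,\zeta_i,w_i,\varepsilon$ as in Lemma \ref{dense}, there is a holomorphic $p\in\mathcal H$ with $|p(\zeta_i)-w_i|<\varepsilon$ for all $i$ and $|p|<\varepsilon$ outside $W$.
\end{Cor}

\begin{proof}
Apply Lemma \ref{dense} with $\sigma=0$ and a smaller $\varepsilon$ to get $u_0$. Subtract from $u_0$ the solution of $\db u=\db u_0$ given by Proposition \ref{solve}.
\end{proof}

The case $W=R$ completes the proof of Theorem \ref{crit}.

\section{An Approximation Theorem}

\noindent{\bf 4.1.} For a bounded continuous function $u$ put $\|u\|_\partial=\limsup_{z\to\infty}|u(z)|$. Let $\mathcal N$ be the space of linear functionals $\nu$ on such functions that vanish on $H^\infty(R)$ and are bounded for this seminorm. Let $\|\nu\|$ be the corresponding norm. The group $G$ acts on $\mathcal N$ by isometries.

Given $\nu\in\mathcal N$ and a smooth compactly supported $(0,1)$-form $\sigma$, solve $\db u=\sigma$ with $u$ bounded. The number $\nu(u)$ depends only on $\sigma$. It vanishes if $\sigma$ is $\db$ of a function with compact support. By Proposition \ref{solve} and translation, it is at most $C\|\nu\|\sup|\sigma|$ when $\sigma$ is supported in a ball of radius $1$. Hence there is a holomorphic $1$-form $\omega=\omega_\nu$ on $R$ with $|\omega|\le C\|\nu\|$ and
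\begin{equation}\label{dual}
\nu(u)=\int\db u\wedge\omega
\end{equation}
for every smooth bounded $u$ such that $\db u$ has compact support. This section proves the following result.

\begin{Th}\label{approx}
There is $N$, depending only on $R$, with the following property. If $f:R\to\Co^n$ is holomorphic, $|f|\le1$ and $0<\varepsilon<1$, then there is a smooth $\psi:R\to\Co^n$ such that
\[
|\psi-f|\le3\varepsilon,\qquad |d\psi|\le C,\qquad \int_R|\omega_\nu|\,|d\psi|\,dA\le C\varepsilon^{-2N}\|\nu\|\quad\text{for all }\nu\in\mathcal N.
\]
\end{Th}

Fix $f$, which we may assume nonconstant. Until \S4.4, also fix $\nu$ with $\omega=\omega_\nu\neq0$, and put
\[
a_x=\sup_{B_x}|\omega|,\qquad b_x=\sup_{B(z_x,4D)}|df|.
\]
For $h\in H^\infty(R)$, the functional $\chi\mapsto\nu(\chi h)$ on $C(R\cup\En)$ is a measure $\nu_h$ on $\En$. By \eqref{dual}, $\nu_h(T_x)=\int_{\gamma_x}h\,\omega$.

Let $\mathcal P_0(x)$ be the trivial partition of the set of ends of $T_x$. For $j\ge1$, let $\mathcal P_j(x)$ be its partition according to the components of $R\setminus\overline{B(z_x,j+D)}$. Put
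\[
[\nu_h]_x=\sum_{j\ge0}e^{-\alpha j}\sum_{Y\in\mathcal P_j(x)}|\nu_h(Y)| .
\]

By Corollary \ref{interp}, there are closed coordinate disks $\Delta^\pm\subset T^\pm\cap B(z_*,D)$ and holomorphic $p^\pm\in\mathcal H$ with $|p^\pm|\ge1$ on $\Delta^\pm$ and $|p^\pm|\le1/2$ on $\gamma$. Let $\Delta_x$ be the one of the disks $x\Delta^\pm$ that lies in $T_x$. Let $\Delta_x'$ be the concentric disk of half the radius.

\begin{Lm}\label{local}
There is $\theta\in(0,1)$, depending only on $R$, such that for all $h\in H^\infty(R)$ and $x\in E$,
\[
\sup_{\Delta_x}|h\omega|\le C\,[\nu_h]_x^{\theta}\,\bigl(\sup_{B_x}|h\omega|\bigr)^{1-\theta}.
\]
\end{Lm}

\begin{proof}
Translate by $x^{-1}$, so that the branch is $T=T^\pm$, the disk is $\Delta=\Delta^\pm$ with coordinate $\zeta$, and $p=p^\pm$. Fix a cutoff $\chi_0$ equal to $1$ near $\Delta$ and supported in a slightly larger disk in $T$. For $z\in\Delta$, Proposition \ref{solve} gives $u_z$ with $\|u_z\|_{\mathcal H}\le C$ such that
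\[
k_z=\frac{\chi_0}{\zeta-\zeta(z)}-u_z
\]
is meromorphic, with its only pole at $z$.

Apply \eqref{dual} to $\chi p^mk_zh$. Here $\chi\in\mathcal L$ vanishes near $z$ and outside a thin neighbourhood of $\overline T$, and equals $1$ on $\overline T$ outside a small disk about $z$. Stokes' theorem gives
\[
|p(z)|^m\,|h\omega|(z)\le C\Bigl|\int_\gamma p^mk_zh\,\omega\Bigr|+C\Bigl|\int_{\text{ends of }T}p^mu_z\,d\nu_h\Bigr| .
\]
The first term is at most $C2^{-m}\sup_{B_x}|h\omega|$. In the second, approximate $p^mu_z$ by functions constant on the cells of $\mathcal P_j(x)$ and telescope in $j$. This bounds the term by $CC_1^m[\nu_h]_x$, where $C_1=2+\max\|p^\pm\|_{\mathcal H}$. Optimizing over $m\ge0$ proves the lemma with $\theta=\log2/\log(2C_1)$.
\end{proof}

\noindent{\bf 4.2.} Put $\mathbf f=(1,f_1,\dots,f_n)$. Let $\lambda=(\nu_1,\nu_{f_1},\dots,\nu_{f_n})$, a $\Co^{n+1}$-valued measure with total variation $|\lambda|(\En)\le C\|\nu\|$. Its \emph{defect}
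\[
\df(Y)=|\lambda|(Y)-|\lambda(Y)|
\]
is nonnegative. By the triangle inequality, $\sum\df(Y_i)\le\df(Y)$ for disjoint Borel sets $Y_i\subset Y$. Define
\[
\Gamma_x=\sum_{j\ge0}e^{-\alpha j}\Bigl(\sum_{Y\in\mathcal P_j(x)}|\lambda(Y)|-|\lambda(T_x)|\Bigr).
\]
Clearly
\begin{equation}\label{one}
[\nu_1]_x\le C\bigl(|\lambda(T_x)|+\Gamma_x\bigr),\qquad |\lambda(T_x)|\le Ca_x .
\end{equation}

\begin{Lm}\label{gain}
We have $\sum_x\Gamma_x\le C\|\nu\|$, and
\begin{equation}\label{gainlow}
\sup_{\Delta_x'}|\omega|^2|df|\le Ca_x^2\,(\Gamma_x/a_x)^{\theta/2}.
\end{equation}
\end{Lm}

\begin{proof}
The \emph{depth} of $x$ is the number of branches $T_y\supset T_x$; it is finite. Fix $j$. By Lemma \ref{tree}(b) there is an integer $m\le C(j+1)$ such that, if $T_y\subset T_x$ and the depths differ by $m$, then $T_y$ misses $\overline{B(z_x,j+D)}$. The ends of $T_y$ then lie in one cell of $\mathcal P_j(x)$. So the $j$-th bracket in $\Gamma_x$ equals
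\[
\df(T_x)-\sum_{Y\in\mathcal P_j(x)}\df(Y)\le\df(T_x)-\sum_y\df(T_y),
\]
the last sum being over these $y$. The right sides telescope over each residue class of depths modulo $m$. Their total is at most $m|\lambda|(\En)$. Summing over $j$ proves the first claim.

For \eqref{gainlow} we may assume $\Gamma_x\le a_x$. Choose a unit vector $v$ with $\lambda(T_x)=|\lambda(T_x)|v$. Let $\Pi$ be the orthogonal projection onto $v^\perp$, and put $h=\Pi\mathbf f$, so that $\nu_h=\Pi\lambda$. We have $|\Pi w|^2\le2|w|(|w|-\operatorname{Re}\langle w,v\rangle)$ for every vector $w$. The Cauchy--Schwarz inequality and \eqref{one} now give
\[
[\nu_h]_x\le C\bigl((|\lambda(T_x)|+\Gamma_x)\Gamma_x\bigr)^{1/2}\le C(a_x\Gamma_x)^{1/2}.
\]
Lemma \ref{local}, applied to each component of $h$, yields $\sup_{\Delta_x}|h\omega|\le Ca_x(\Gamma_x/a_x)^{\theta/2}$.

Next, $|df|\le|\mathbf f\wedge d\mathbf f|\le C(|h|+|dh|)$. In the coordinate on $\Delta_x$ we have $h'\omega^2=(h\omega)'\omega-(h\omega)\omega'$. Cauchy's estimates therefore give $|\omega|^2|df|\le Ca_x\sup_{\Delta_x}|h\omega|$ on $\Delta'_x$.
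\end{proof}

\noindent{\bf 4.3.} Inequality \eqref{gainlow} is weak where $\omega$ varies rapidly. The logarithmic weight in the next proof lets us use it only at points where this loss is a fixed power of $|df|$.

\begin{Prop}\label{LP}
There is $N\ge1$, depending only on $R$, such that $\sum_xa_xb_x^N\le C\|\nu\|$.
\end{Prop}

\begin{proof}
Put $K=12/\theta$. For a large constant $A$, to be chosen, let
\[
U=A+\log\frac1{|df|}\ge A,\qquad \Psi=\log|\omega|+K\log|df|-A\log U .
\]
The function $e^\Psi$, extended by $0$ at the zeros of $df$, is continuous and bounded. Given $z$ with $e^{\Psi(z)}>0$, choose $w$ maximizing $\Psi(w)-2d(z,w)$. Then
\begin{equation}\label{contact}
\Psi\le\Psi(w)+2d(w,\cdot)\quad\text{on }R.
\end{equation}
Choose $x$ with $w\in B_x$. We show that $e^{\Psi(w)}\le C\Gamma_x$.

Write $M=M_{w,3D}$ and $t=U/U(w)$. Until $A$ is fixed, constants do not depend on $A$. By \eqref{sub} for $df$, we have $M(t-1)\le C/A$. By \eqref{sub} for $\omega$ and $df$, together with \eqref{contact}, we have $-AM\log t\le C$. Hence
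\[
M(t-1-\log t)\le C/A .
\]
It follows that $M|t-1|$ and $M|\log t|$ tend to $0$ as $A\to\infty$, uniformly in all the data. Moreover $-AM\log t\ge-AM(t-1)\ge-C$, so $M(\Psi-\Psi(w))\ge-C$ by \eqref{sub}. With \eqref{contact} this gives $M|\Psi-\Psi(w)|\le C$. Now
\[
X:=\log\frac{|\omega|}{|\omega(w)|}=\Psi-\Psi(w)+KU(w)(t-1)+A\log t .
\]
Since $A\le U(w)$, the ratio $M|X|/U(w)$ tends to $0$ uniformly as $A\to\infty$. We can therefore fix $A$ so that
\begin{itemize}
\item $X\le U(w)$ on $B_x$, by \eqref{sub};
\item $X\ge-U(w)$ and $t\le2$ at some point of $\Delta'_x$, by Chebyshev's inequality.
\end{itemize}
At that point $|\omega|^2|df|\ge a_x^2e^{-6U(w)}$. So \eqref{gainlow} yields
\[
\Gamma_x\ge c\,a_xe^{-KU(w)}\ge c\,|\omega(w)|\,|df(w)|^K\ge c\,e^{\Psi(w)} .
\]

The function $|df|\,U^A$ is bounded. Hence, for all $z$,
\[
|\omega(z)|\,|df(z)|^{K+1}\le Ce^{\Psi(z)}\le C\sum_xe^{-2d(z,z_x)}\Gamma_x .
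\]
By Lemma \ref{gain},
\begin{equation}\label{pointsum}
\sum_x\sup_{B(z_x,7D)}|\omega|\,|df|^{K+1}\le C\|\nu\| .
\end{equation}

Finally, choose $z\in\overline B_x$ with $|\omega(z)|=a_x$. There is a point within $5D$ of $z$ at which $|df|=b_x$. Apply \eqref{sub} on the unit ball about that point. Since $\log|df|\le0$, we get $M_{z,6D}\log|df|\ge-C_2(1+\log(1/b_x))$, where $C_2\geq1$ depends only on $D$. Also $M_{z,6D}\log|\omega|\ge\log a_x-C$. So the $x$-th term of \eqref{pointsum} is at least $c\,a_xb_x^N$, with $N=C_2(K+1)$.
\end{proof}

\noindent{\bf 4.4.} Fix a smooth partition of unity $\varphi_x$ subordinate to the balls $B_x$, with $|d\varphi_x|\le C$. Let $\mathcal K$ be the set of maps $\sum\varphi_x\psi_x$, where
\[
\psi_x=t_xf+w_x,\quad 0\le t_x\le1,\quad w_x\in\Co^n,\quad|w_x|\le1,\quad |\psi_x-f|\le3\varepsilon\ \text{ on }B_x .
\]
This set is convex, and compact for locally uniform convergence of all derivatives. Its elements satisfy $|\psi-f|\le3\varepsilon$ and $|d\psi|\le C$.

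\begin{Lm}\label{stop}
If $\nu^1,\dots,\nu^m\in\mathcal N$ and $\sum\|\nu^i\|=1$, then some $\psi\in\mathcal K$ satisfies
\[
\sum_i\int_R|\omega_{\nu^i}|\,|d\psi|\,dA\le C\varepsilon^{-2N},
\]
with $C$ independent of $m$.
\end{Lm}

\begin{proof}
We may discard the $\nu^i$ whose forms vanish. A superscript $i$ marks the objects attached to $\nu^i$. We now write
\[
a_x=\sum_ia_x^i,\qquad\Gamma_x=\sum_i\Gamma^i_x,\qquad\Lambda_x=\sum_i|\lambda^i(T_x)| .
\]
The $a_x$ are positive and bounded, $\sum\Gamma_x\le C$, and $\sum a_xb_x^N\le C$.

\emph{Step 1: regular indices.} Call $x,y$ \emph{neighbours} if $d(x,y)\le4D$. Each index has at most $N_0$ neighbours, itself included. Put $Q=2^{N+1}N_0$. Call $x$ \emph{regular} if $a_y\le Qa_x$ for all its neighbours $y$.

Let $\tilde a^i_x$ be the sum of $a_y^i$ over the neighbours of $x$. It bounds $|\omega^i|$ on $B(z_x,2D)$. Combine Lemma \ref{local} for $h=1$, inequality \eqref{one}, and the two-constants theorem in $B(z_x,2D)$. For a fixed $\theta'\in(0,1)$ this gives
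\[
a_x^i\le C\bigl(|\lambda^i(T_x)|+\Gamma_x^i\bigr)^{\theta'}(\tilde a_x^i)^{1-\theta'}.
\]
Summing over $i$ by H\"older's inequality, we obtain
\begin{equation}\label{reg}
a_x\le C(\Lambda_x+\Gamma_x)\quad\text{for regular }x .
\end{equation}

\emph{Step 2: stopping branches.} Define $\mathcal S\subset E$ by induction on depth. The \emph{predecessor} of $x$ is the index $s\in\mathcal S$ with the smallest $T_s\supsetneq T_x$, if there is one. We put $x$ in $\mathcal S$ if $x$ is regular and $|f(z_x)-f(z_s)|>\varepsilon$. If there is no predecessor, $f(z_s)$ is replaced by $0$.

For $z\in R$ put $F(z)=f(z_s)$, where $T_s$, $s\in\mathcal S$, is the smallest branch whose closure contains $z$. Put $F(z)=0$ if there is none. Then $F$ is locally constant off the curves $\gamma_s$, $s\in\mathcal S$, and
\begin{equation}\label{close}
|f(z_x)-F(z_x)|\le\varepsilon\quad\text{for regular }x .
\end{equation}
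We claim that
\begin{equation}\label{pack}
\sum_{s\in\mathcal S}a_s\le C\varepsilon^{-2N}.
\end{equation}

Let $\mathcal S'\subset\mathcal S$ be finite and closed under taking predecessors. Fix $i$ and $s\in\mathcal S'$, and let $y$ run over the elements of $\mathcal S'$ with predecessor $s$. The branches $T_y$ are disjoint. For every $x$, the vector $\lambda^i(T_x)=\int_{\gamma_x}\mathbf f\omega^i$ lies within $Cb_xa_x^i$ of the complex line through $\mathbf f(z_x)$. Choose a unit vector $v$ on the line through $\mathbf f(z_s)$ with $\langle\lambda^i(T_s),v\rangle\ge0$. Since $|f(z_y)-f(z_s)|>\varepsilon$, we have
\begin{align*}
|\lambda^i(T_s)|&\le\langle\lambda^i(T_s),v\rangle+Cb_sa_s^i,\\
|\langle\lambda^i(T_y),v\rangle|&\le(1-\varepsilon^2/8)\,|\lambda^i(T_y)|+Cb_ya_y^i .
\end{align*}
Split the ends of $T_s$ into those of the $T_y$ and the rest, and estimate the rest by total variation. The result is
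\[
\frac{\varepsilon^2}8\sum_y|\lambda^i(T_y)|\le\df^i(T_s)-\sum_y\df^i(T_y)+Cb_sa_s^i+C\sum_yb_ya_y^i .
\]
Sum over $s$ and $i$; the defects telescope. The elements of $\mathcal S'$ without predecessor have disjoint branches, so their $\Lambda_s$ add up to at most $C$. With \eqref{reg} we get
\[
\varepsilon^2\sum_{\mathcal S'}a_s\le C+C\sum_{\mathcal S'}b_sa_s .
\]
Now use $b_s\le\eta+\eta^{1-N}b_s^N$ with $\eta$ a small multiple of $\varepsilon^2$. Absorbing the first term gives $\sum_{\mathcal S'}a_s\le C\varepsilon^{-2N}$, and \eqref{pack} follows.

\emph{Step 3: bad indices.} Call $x$ \emph{bad} if $\sup_{B_x}|f-F(z_x)|>3\varepsilon$. Starting from a bad $x=x_0$, form a chain of neighbours $x_0,\dots,x_k$ with $a_{x_{j+1}}>Qa_{x_j}$ and $x_k$ regular. This is possible because the $a_y$ are positive and bounded. There are two cases.

Suppose that $F(z_{x_j})\ne F(z_{x_{j+1}})$ for some $j<k$. A shortest geodesic between these points meets some $\gamma_s$, $s\in\mathcal S$. So $x_j$ or $x_{j+1}$ is a neighbour of the regular index $s$, and
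\[
a_x\le Q^{1-j}a_s .
\]
For given $s$ and $j$, at most $N_0^{j+2}$ indices $x$ arise in this way.

Otherwise $F(z_{x_k})=F(z_x)$, and \eqref{close} gives $2\varepsilon\le C\sum_{j\le k}b_{x_j}$. Then $b_{x_j}\ge c\,\varepsilon2^{-j}$ for some $j$, whence
\[
a_x\le C\varepsilon^{-N}(2^N/Q)^j\,a_{x_j}b_{x_j}^N .
\]
For given $x_j$ and $j$, at most $N_0^j$ indices $x$ arise.

By the choice of $Q$, both series in $j$ converge. Hence $\sum_{x\text{ bad}}a_x\le C\varepsilon^{-2N}$.

\emph{Step 4: the map $\psi$.} Put $\psi_x=f$ if $x$ is bad, and $\psi_x=F(z_x)$ otherwise. Then $\psi=\sum\varphi_x\psi_x\in\mathcal K$. If $d\psi(z)\ne0$, then either $z\in B_x$ with $x$ bad, or $z\in B_x\cap B_y$ with $F(z_x)\ne F(z_y)$. In the second case $x$ is a neighbour of some $s\in\mathcal S$, so $a_x\le Qa_s$. The sum in the lemma is therefore at most $C\sum_{x\text{ bad}}a_x+C\sum_{\mathcal S}a_s\le C\varepsilon^{-2N}$.
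\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
For $\nu\in\mathcal N$ and a compact set $Z\subset R$, the function
\[
\Phi_{\nu,Z}(\psi)=\int_Z|\omega_\nu|\,|d\psi|\,dA-C\varepsilon^{-2N}\|\nu\|
\]
is convex and continuous on $\mathcal K$; here $C$ is the constant of Lemma \ref{stop}. By that lemma and homogeneity in $\nu$, every finite convex combination of these functions is nonpositive somewhere on $\mathcal K$. By the minimax theorem \cite{F}, any finitely many of them are nonpositive at a common point. By compactness, so are all of them.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{Prop}\label{dbar}
Let $w:R\to[0,1]$ be continuous and satisfy $\int w|\omega_\nu|\,dA\le\|\nu\|$ for all $\nu\in\mathcal N$. Then for every smooth $(0,1)$-form $\sigma$ with $|\sigma|\le w$ there is a smooth $u$ with $\db u=\sigma$ and $\sup_R|u|\le C$.
\end{Prop}

\begin{proof}
By truncation and weak-$*$ compactness, we may assume that $\sigma$ has compact support. Proposition \ref{solve} gives a bounded solution $u_0$. By the Hahn--Banach theorem and \eqref{dual},
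\[
\inf_{h\in H^\infty(R)}\|u_0-h\|_\partial=\sup_{\nu\in\mathcal N,\ \|\nu\|\le1}\Bigl|\int\sigma\wedge\omega_\nu\Bigr|\le C .
\]
So there is a bounded solution $u$ with $\|u\|_\partial\le C$.

It remains to bound $u(z)$ at an arbitrary point $z$. The hypothesis on $w$ is preserved by translations, so we may assume $z\in\overline{B(z_*,D)}$. By Corollary \ref{interp} and the compactness of this ball, there are $q^\pm\in H^\infty(R)$ with
\[
q^\pm(z)=1,\qquad\|q^\pm\|_\infty\le C,\qquad|q^\pm|\le1/2\ \text{ outside }T^\pm\cup B(z_*,D+1).
\]
We can therefore write
\[
\sigma=\sigma_0+(1-q^+)\sigma_++(1-q^-)\sigma_-,
\]
with smooth compactly supported forms such that $\sigma_0$ is supported in $B(z_*,D+2)$, $|\sigma_0|\le1$ and $|\sigma_\pm|\le2w$. Solve $\db v_0=\sigma_0$ with $|v_0|\le C$ by Proposition \ref{solve}. Solve $\db v_\pm=\sigma_\pm$ with $\|v_\pm\|_\partial\le C$ as above. Then
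\[
v=v_0+(1-q^+)v_++(1-q^-)v_-
\]
satisfies $\db v=\sigma$, $\|v\|_\partial\le C$ and $|v(z)|\le C$. The maximum principle for the holomorphic function $u-v$ gives $|u(z)|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{wermer}, the results of Sections 3 and 4 apply. Let $f$ satisfy \eqref{data}, and take $\psi$ from Theorem \ref{approx} with $\varepsilon=\delta/6$. Then
\[
\operatorname{Re}\langle f,\psi\rangle\ge|f|^2-\tfrac12\delta|f|\ge\tfrac12\delta^2 .
\]
The smooth functions $h_j=\bar\psi_j/\langle f,\psi\rangle$ satisfy
\[
\sum f_jh_j=1,\qquad|h_j|\le C\delta^{-2},\qquad|\db h_j|\le C\delta^{-4}|d\psi| .
\]
Apply Proposition \ref{dbar} with $w=c\,\delta^{2N}|d\psi|$. It gives functions $u_{jk}$ with $\db u_{jk}=h_j\db h_k$ and $|u_{jk}|\le C\delta^{-2N-6}$. Put
\[
g_k=h_k+\sum_j(u_{kj}-u_{jk})f_j .
\]
Then $\sum f_kg_k=1$ by antisymmetry, and
\[
\db g_k=\db h_k+h_k\sum_jf_j\,\db h_j-\db h_k\sum_jf_jh_j=0 .
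\]
This proves the theorem with $\kappa=2N+6$.
\end{proof}

\begin{thebibliography}{NTV}
\bibitem[A]{A} N. Alling, A proof of the corona conjecture for finite open Riemann surfaces, Bull. Amer. Math. Soc. 70 (1964), 110--112.
\bibitem[BD]{BD} D. Barrett and J. Diller, A new construction of Riemann surfaces with corona, J. Geom. Anal. 8 (1998), 341--347.
\bibitem[Br1]{Br1} A. Brudnyi, Projections in the space $H^\infty$ and the corona theorem for subdomains of coverings of finite bordered Riemann surfaces, Ark. Mat. 42 (2004), 31--59.
\bibitem[Br2]{Br2} A. Brudnyi, Corona theorem for $H^\infty$ on coverings of Riemann surfaces of finite type, arXiv:math/0702801.
\bibitem[Br3]{Br3} A. Brudnyi, On stable rank of $H^\infty$ on coverings of finite bordered Riemann surfaces, arXiv:2007.05420.
\bibitem[C1]{C1} L. Carleson, Interpolations by bounded analytic functions and the corona problem, Ann. of Math. 76 (1962), 547--559.
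\bibitem[C2]{C2} L. Carleson, On $H^\infty$ in multiply connected domains, Conference on Harmonic Analysis in Honor of Antoni Zygmund, Vol.~II, Wadsworth, 1983, 349--372.
\bibitem[F]{F} K. Fan, Minimax theorems, Proc. Nat. Acad. Sci. USA 39 (1953), 42--47.
\bibitem[Gam]{Gam} T. Gamelin, Uniform Algebras and Jensen Measures, Cambridge Univ. Press, 1978.
\bibitem[Gar]{Gar} J. Garnett, Bounded Analytic Functions, Academic Press, 1981.
\bibitem[GJ]{GJ} J. Garnett and P. Jones, The corona theorem for Denjoy domains, Acta Math. 155 (1985), 27--40.
\bibitem[JM]{JM} P. Jones and D. Marshall, Critical points of Green's function, harmonic measure, and the corona problem, Ark. Mat. 23 (1985), 281--314.
\bibitem[L]{L} F. L\'arusson, Holomorphic functions of slow growth on nested covering spaces of compact manifolds, Canad. J. Math. 52 (2000), 982--998.
\bibitem[M]{M} B. Maskit, Kleinian Groups, Springer, 1988.
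\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on non-homogeneous spaces, Acta Math. 190 (2003), 151--239.
\bibitem[St]{St} G. Stolzenberg, Uniform approximation on smooth curves, Acta Math. 115 (1966), 185--198.
\bibitem[S]{S} E. L. Stout, Bounded holomorphic functions on finite Riemann surfaces, Trans. Amer. Math. Soc. 120 (1965), 255--285.
\bibitem[W]{W} J. Wermer, Function rings and Riemann surfaces, Ann. of Math. 67 (1958), 45--71.
\end{thebibliography}

\end{document}
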